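\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\P{\mathbb P}
\def\J{\mathcal J}
\def\M{\mathcal M}
\def\Cs{\mathcal C_*}
\def\V{\mathcal V}
\def\rat{\mathrm{Rat}}
\def\bif{\mathrm{bif}}
\def\supp{\operatorname{supp}}
\def\dist{\operatorname{dist}}
\def\eps{\varepsilon}
\def\hA{\widehat A}
\def\hT{\widehat T}

\title{Summability, density and the bifurcation measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a rational map all of whose critical points are summable, for instance any Collet--Eckmann map. We show that $f$ is a Lebesgue density point of the set of Collet--Eckmann maps lying in the support of the bifurcation measure $\mu_\bif$. In particular, every Collet--Eckmann map is a limit of hyperbolic maps. We also show that $\mu_\bif$-almost every map is Collet--Eckmann, and we compute the exponent of its critical orbits. Thus the support of $\mu_\bif$ has Lebesgue density one at $\mu_\bif$-almost every point, although $\mu_\bif$ turns out to be singular.
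\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $d\ge2$. Let $\rat_d$ be the manifold of degree $d$ rational maps of $\P^1$, and let $\M_d$ be its quotient by M\"obius conjugacy. A map $f$ has a Julia set $\J_f$ and a measure of maximal entropy $\mu_f$, with Lyapunov exponent $L(f)\geq\frac12\log d$. By DeMarco \cite{DeM}, the support of the current $T_\bif=dd^cL$ is the bifurcation locus. The \emph{bifurcation measure} of Bassanelli and Berteloot \cite{BB} is the measure $\mu_\bif=(dd^cL)^{2d-2}$ on $\M_d$. Each point of its support is a limit of hyperbolic classes.

A map $f$ is \emph{Collet--Eckmann} if $|(f^n)'(f(c))|\ge e^{n\gamma-\gamma_0}$ for some $\gamma,\gamma_0>0$, all critical points $c$ and all $n\ge0$. Derivatives are measured in the spherical metric. Put
\[CE_\bif:=\{g\in\rat_d:\ g\text{ is Collet--Eckmann and }[g]\in\supp(\mu_\bif)\}.\]
Following Rees \cite{Re} and Aspenberg \cite{As13}, Astorg, Gauthier, Mihalache and Vigny \cite{AGMV} proved that the image of $CE_\bif$ has positive volume near each point of $\supp(\mu_\bif)$. Their maps are perturbations of postcritically finite maps, and obey several restrictions on the recurrence of critical points. They asked the following.

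\begin{question}
Is every Collet--Eckmann rational map a limit of hyperbolic maps?
\end{question}

We answer this question, and replace positive volume by full density, for a larger class of maps.

\begin{definition}
A map $f\in\rat_d$ is \emph{summable} if each critical point $c$ either is attracted by an attracting cycle or satisfies $\sum_{n\ge0}|(f^n)'(f(c))|^{-1}<\infty$.
\end{definition}

\begin{Theorem}\label{tm:density}
Let $f\in\rat_d$ be summable.
\begin{enumerate}
\item If $\J_f=\P^1$, then $f$ is a Lebesgue density point of $CE_\bif$ in $\rat_d$.
\item If $\J_f\ne\P^1$, then $f$ is a Lebesgue density point of hyperbolic maps in $\rat_d$.
\end{enumerate}
If the derivatives grow exponentially at all critical values in $\J_f$, then in both cases the proportion of exceptions in the ball of radius $\eps$ about $f$ is $O(\eps^\kappa)$ for some $\kappa>0$.
\end{Theorem}

Nothing is assumed about recurrence. Multiple critical points and flexible Latt\`es maps are allowed, and density is always taken in the whole of $\rat_d$. As with the definition of Collet--Eckmann maps in \cite{AGMV}, our definition does forbid a critical point in $\J_f$ to land on a critical point.

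\begin{Corollary}\label{cor:approx}
The class of every summable map with $\J_f=\P^1$, and in particular of every Collet--Eckmann map, belongs to $\supp(\mu_\bif)$. Every summable map is a limit of hyperbolic maps.
\end{Corollary}

Our second result says that Theorem~\ref{tm:density} applies at almost every point of the support.

\begin{Theorem}\label{tm:typical}
For $\mu_\bif$-almost every $[f]\in\M_d$ and every critical point $c$ of $f$,
\[\frac1n\sum_{j<n}\delta_{f^j(c)}\longrightarrow\mu_f\qquad\text{and}\qquad\frac1n\log|(f^n)'(f(c))|\longrightarrow L(f).\]
In particular $f$ is Collet--Eckmann, and $[f]$ is a Lebesgue density point of the set of Collet--Eckmann classes in $\supp(\mu_\bif)$.
\end{Theorem}

This contains the main theorem of \cite{AGMV}, since an open set meeting the support has positive $\mu_\bif$-measure. One cannot have density one at every point of the support. Indeed, classes with a neutral cycle of multiplier $w\neq1$ are dense in it \cite{Ga}, and at such a class the set $\{|w|<1\}$ has density $1/2$ and misses the support.

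\begin{Corollary}\label{cor:dim}
For $\mu_\bif$-almost every $[f]$,
\[\lim_{r\to0}\frac{\log\mu_\bif(B([f],r))}{\log r}=(2d-2)\frac{\log d}{L(f)}<\dim_{\mathbb R}\M_d .\]
Hence $\mu_\bif$ is singular with respect to the volume of $\M_d$.
\end{Corollary}

Let us compare with earlier work. Aspenberg \cite{As21} proved that a \emph{slowly recurrent} Collet--Eckmann map with $\J_f=\P^1$ is a density point of Collet--Eckmann maps, among maps with the same critical multiplicities. Aspenberg, Bylund and Cui obtained the density statement (2) under exponential growth, assuming either slow recurrence and fixed multiplicities \cite{ABC1}, or a single critical point in the Julia set \cite{ABC2}. For exponential growth and $\J_f\ne\P^1$, approximation by hyperbolic maps is noted in \cite{As09}. Flexible Latt\`es maps lie in the support by \cite{BG}. Our model for Theorem~\ref{tm:density} is the theorem of Gao and Shen \cite{GaS} on summable interval maps.

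The analogue of Theorem~\ref{tm:typical} on critical orbits for the harmonic measure of the Mandelbrot set goes back to Graczyk and \'Swi\k{a}tek \cite{GS1,GS2} and Smirnov \cite{Sm}. Dujardin and Favre \cite{DF} showed that a polynomial which is typical for the bifurcation measure is topologically Collet--Eckmann. De Th\'elin, Gauthier and Vigny \cite{DGV2} obtained the lower bound $\frac12\log d$ for the exponent of one marked point, almost everywhere for the trace of its bifurcation current; see also \cite{JX} for families over curves. These results do not reach $\mu_\bif$. Estimates of the pointwise dimension under hypotheses on the critical orbits appear in \cite{DGV1}, and a mixing property of $\mu_\bif$ related to our Lemma~\ref{lm:equi} appears in \cite{DT}.

The proof of Theorem~\ref{tm:density} uses the binding of Benedicks and Carleson \cite{BC} and Tsujii's distortion sum $A_n$ \cite{Ts}, as do \cite{GaS,AGMV}. It is organized as follows.
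\begin{itemize}
\item The $n$-th iterate has bounded distortion at scale $1/A_n$ around a critical value. We exclude the parameters for which the jumps of $\log A_n$ fill too large a proportion of the scales. A count of nested squares shows that they are rare.
\item For the other parameters, we follow a quantity $\Phi_n$ which gains a large factor at each binding. It outgrows the relevant power of $A_n$, and this reproduces the summability needed for further bindings.
\item The same inequality shows that at most scales, all critical values reach the large scale. We conclude with the large scale argument of \cite{AGMV}.
\end{itemize}

\subsection*{Structure of the paper}
Section~\ref{sec:currents} fixes notation for currents. Section~\ref{sec:summable} deals with transversality and distortion near a summable map, and Section~\ref{sec:good} with the exclusion of parameters. Section~\ref{sec:typical}, which is independent of these two, studies typical marked orbits by pluripotential theory. The main results are proved in Section~\ref{sec:proofs}.

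\section{Basics on bifurcation currents}\label{sec:currents}

See \cite[\S2]{AGMV} and \cite{DF} for this section. Let $(f_\lambda)_{\lambda\in\Lambda}$ be a holomorphic family, let $\hat f(\lambda,z)=(\lambda,f_\lambda(z))$, and let $\omega$ be the Fubini--Study form of mass one in the variable $z$. Then
\[\hT_k:=d^{-k}(\hat f^k)^*\omega=\omega+dd^c\mathsf g_k\longrightarrow\hT=\omega+dd^c\mathsf g,\]
where, locally in $\lambda$, the function $\mathsf g$ is H\"older and $\|\mathsf g-\mathsf g_k\|_\infty=O(d^{-k})$. The slice of $\hT$ at $\lambda$ is $\mu_\lambda:=\mu_{f_\lambda}$.

For a holomorphic map $a:\Lambda\to\P^1$, write $\xi_n(\lambda)=f_\lambda^n(a(\lambda))$ and $\Gamma_n(\lambda)=(\lambda,\xi_n(\lambda))$. The bifurcation current of $a$ is
\begin{equation}\label{eq:Ta}
T_a:=\Gamma_0^*\hT=d^{-n}\Gamma_n^*\hT=d^{-n}\big(\xi_n^*\omega+dd^c(\mathsf g\circ\Gamma_n)\big).
\end{equation}
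If the critical points are simple and marked, with values $v_i$, then $T_\bif^{2d-2}$ is a positive multiple of $\bigwedge_iT_{v_i}$.

We call a map \emph{generic} if its critical points are simple, their orbits are infinite and pairwise disjoint, it has no nontrivial automorphism, and it is not a Latt\`es map. The other maps lie in countably many proper subvarieties. They are negligible for the Lebesgue measure, and also for $\mu_\bif$, which has continuous potential.

\section{Summable maps and the large scale condition}\label{sec:summable}

In Sections~\ref{sec:summable} and~\ref{sec:good}, $f$ is a summable map which is not hyperbolic. We write $\Cs(f)$ for its set of critical points in $\J_f$, and $\V(f)=f(\Cs(f))$. The series in the definition diverges for a critical point in the Fatou set, so all such points are attracted by attracting cycles. In particular $f$ has no parabolic cycle. The spherical distance is normalized so that $\P^1$ has diameter one. In this section, the constants implicit in $\lesssim$ and $\asymp$ depend only on $f$.

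Let $\widetilde B(c,\delta)$ be the component of $f^{-1}(B(f(c),\delta))$ containing $c$. We use the following known facts.

\begin{theorem}[Przytycki, Rivera-Letelier, Shen]\label{tm:known}\
\begin{enumerate}
\item[(a)] The Fatou set of $f$ is a union of attracting basins.
\item[(b)] For each neighborhood $V$ of $\Cs(f)$ there are $C,\gamma>0$ such that $|(f^n)'(x)|\ge Ce^{\gamma n}$ whenever $x,\dots,f^{n-1}(x)\in\J_f\setminus V$.
\item[(c)] Let $r>1$ and let $\delta>0$ be small enough. If $c\in\Cs(f)$, $n\ge0$, and a component $U$ of $f^{-n}(\widetilde B(c,r\delta))$ is within distance $\delta$ of a critical value, then $\operatorname{diam}U<\delta$.
\item[(d)] If $f$ has an invariant line field on $\J_f$, then $f$ is a flexible Latt\`es map.
\end{enumerate}
\end{theorem}

Items (c) and (a) come from \cite[Theorem A and Corollary 8.3]{RL1}, and (b) from \cite[proof of Lemma 3.1]{Pr}; see \cite[\S2.1]{RS}. There (b) is stated for whole orbits, and the version for segments follows by compactness. For (d), if $\J_f$ has positive area then almost all its points are conical by \cite[Theorem II]{RS}. One concludes by \cite[Th\'eor\`eme VII.22]{BM} and \cite[Corollary 3.18]{Mc}.

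\subsection{Transversality}

A vector $\dot f\in T_f\rat_d$ is a holomorphic section of $f^*T\P^1$. For $c\in\Cs(f)$, $v=f(c)$ and a continuous vector field $X$, define elements of $T_v\P^1\simeq\C$ by
\[\tau_c(\dot f)=\sum_{n\ge0}Df^n(v)^{-1}\dot f(f^n(c)),\qquad\Theta_c(X)=\sum_{n\ge0}Df^n(v)^{-1}X(f^n(v)).\]
If $c(t)$ is a holomorphic critical point in a family $g=g_t$, with value $v=v(t)$, and $\xi_n(t)=g_t^n(v(t))$, the chain rule gives
\begin{equation}\label{eq:der}
\xi_n'(t)=Dg^n(v)\sum_{j=0}^nDg^j(v)^{-1}\dot g(g^j(c))
\end{equation}
whenever $Dg^n(v)\ne0$. Let $m_c$ be the order of vanishing of $f'$ at $c$. Let $E$ be the space of those $\dot f$ with $\dot f(z)-\dot f(c)=O((z-c)^{m_c})$, in local coordinates, at each $c\in\Cs(f)$.

The next proposition is a version of Levin's transversality theorem. We give the argument, which is in essence that of \cite{Av,Le,Ast}, because our hypotheses are slightly different.

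\begin{proposition}\label{prop:trans}
No $\tau_c$ vanishes identically on $E$. If $f$ is generic, the forms $\tau_c$ are linearly independent.
\end{proposition}

\begin{proof}
Each $\Theta_c$ is an absolutely convergent sum of point masses along the orbit of $v$. Its weight at $v$ is $1$, or $(1-w^{-1})^{-1}$ if $v$ is periodic with multiplier $w$. So $\Theta_c\neq0$, and the $\Theta_c$ are independent if $f$ is generic. If the proposition fails, there is thus a combination $\tau=\sum\alpha_c\tau_c$ vanishing on $E$ with $\Theta=\sum\alpha_c\Theta_c\ne0$. It has a single term unless $f$ is generic.

Let $\nu$ be a bounded Beltrami differential. Choose continuous vector fields with $\bar\partial X=\nu$ and $\bar\partial Y=f^*\nu$. The section $X\circ f-Df\cdot Y$ is holomorphic, and it lies in $E$ because $X$ is log-Lipschitz. Hence
\[0=\tau(X\circ f-Df\cdot Y)=\Theta(X)-\Theta(Y).\]
Taking $\nu=0$ and $Y=0$ shows that $\Theta$ kills holomorphic vector fields.

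This is impossible for a flexible Latt\`es map. Such a map is the quotient by $\pm1$ of a torus map $z\mapsto az+b$ with $a\in\mathbb Z$ and $2b=0$ \cite{Mi}, and its critical values come from $2$-torsion points. So the orbit of $v$ has at most two points, and a holomorphic vector field can be prescribed there.

In the other cases, the Cauchy formula gives an integrable quadratic differential $q\ne0$ with $\Theta(X)=\int q\,\bar\partial X$. We obtain $\int q\nu=\int q\,f^*\nu$ for all $\nu$, that is, $f_*q=q$. Then $|q|\le f_*|q|$, with equality since the masses agree. By Poincar\'e recurrence, $q=0$ almost everywhere on attracting basins. Moreover $\nu=\mathbf 1_{q\neq0}\,\bar q/|q|$ satisfies $f^*\nu=\nu$ almost everywhere on $\{q\ne0\}$. Pulling it back gives an invariant line field on $\J_f$, contrary to Theorem~\ref{tm:known}(d).
\end{proof}

For $g$ near $f$, let $\Cs(g)$ be the set of critical points of $g$ near $\Cs(f)$, counted with multiplicity, and let $\V(g)=g(\Cs(g))$. In a local coordinate, the critical points near $c$ are the roots of a polynomial $\zeta^{m_c}+\sum_{k\le m_c-2}p_{c,k}(g)\zeta^k$, where $\zeta$ is measured from their barycenter. The differentials of the $p_{c,k}$ at $f$ are related by a triangular isomorphism to the derivatives of $\dot f$ at $c$ of orders $1,\dots,m_c-1$. These can be prescribed freely, because $f^*T\P^1$ has degree $2d$ and $\sum m_c\le2d-2$. So $p=(p_{c,k})$ is a submersion at $f$, with kernel $E$.

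We can therefore choose coordinates $(t,\lambda)\in\C\times\C^{2d}$ centered at $f$ such that $p$ depends only on $\lambda$ and
\[\tau_*:=\min_{c\in\Cs(f)}|\tau_c(\partial_t)|>0.\]
When $t$ varies, each cluster of critical points is translated. Thus \emph{for fixed $\lambda$, the points of $\Cs(g_{t,\lambda})$ are holomorphic functions of $t$ with uniformly bounded derivatives}. We write $\|g-h\|$ for the sup-norm distance in these coordinates.

\subsection{Distortion estimates}

It is convenient to pretend that the attracting cycles are repelling. Choose a Lipschitz function $\chi\ge0$, compactly supported in the Fatou set of $f$, which equals $2$ near the attracting cycles and the attracted critical points. If $\J_f=\P^1$, then $\chi=0$. For $g$ near $f$, an orbit which meets $\supp\chi$ stays from then on at a definite distance from $\J_f$, and converges to an attracting cycle. Put
\[b_g=|g'|+\chi,\qquad\rho_g=\dist(\cdot,\Cs(g)),\qquad\ell=2d.\]
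The following hold for $g,h$ near $f$ and some $C_0\ge1$.
\begin{description}
\item[(K1)] $b_g(x)\asymp\prod_{c\in\Cs(g)}\dist(x,c)$. Hence $\rho_g^{\ell-2}\lesssim b_g\lesssim\rho_g$ and
\[b_g(y)\lesssim b_g(x)\big(1+\dist(x,y)/\rho_g(x)\big)^{\ell-1}.\]
\item[(K2)] $|\log(b_g(y)/b_g(x))|\lesssim\dist(x,y)/\rho_g(x)$ if $\dist(x,y)\le\rho_g(x)/2$.
\item[(K3)] $|b_g-b_h|\lesssim\|g-h\|$. If $\|g-h\|/b_h(x)$ is small enough, then $\frac12\le\rho_g(x)/\rho_h(x)\le2$.
\item[(K4)] $\dist(g(x),\V(g))\le C_0\rho_g(x)b_g(x)$, and $\dist(v,\V(f))\le C_0\|g-f\|$ for $v\in\V(g)$. Critical values which move holomorphically are $C_0$-Lipschitz in the parameter.
\end{description}
Indeed, (K1) and (K2) follow by factoring the derivative. In (K3), $b_h\lesssim\|g-h\|$ on $\Cs(g)$, so by (K2) this set misses $B(x,\rho_h(x)/2)$; then exchange $g$ and $h$. The first bound in (K4) follows by integrating (K1), the second by applying the first to $f$ at $x\in\Cs(g)$, and the last from $\dot v=\dot g(c)$.

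For an orbit $x_j=g^j(x)$, define
\begin{gather*}
D_n=\prod_{j<n}b_g(x_j),\qquad P_j=\frac{D_j}{\rho_g(x_j)},\qquad A_n=\sum_{j<n}P_j,\qquad\Delta_j=\rho_g(x_j)b_g(x_j),\\
\Phi_j=D_{j+1}P_j^{\ell-1}=\Delta_jP_j^\ell=D_{j+1}^\ell\Delta_j^{1-\ell},\qquad\Psi_n=A_n^{1-\ell}\max_{j<n}\Phi_j .
\end{gather*}
We write $D_n(g,x)$, etc., when needed. At a first time with $x_j\in\Cs(g)$ we put $P_j=\Phi_j=\infty$. Note that
\begin{equation}\label{eq:basic}
D_n\lesssim D_{n-1}\le A_n,\qquad\Phi_j\gtrsim\frac{D_j^\ell}{\rho_g(x_j)},\qquad\frac{\Phi_{i+1+j}(g,x)}{\Phi_i(g,x)}=\Delta_i^{\ell-1}\Phi_j(g,x_{i+1}).
\end{equation}
Let $W=1+2\max_{v\in\V(f)}\sum_{j\geq0}D_j(f,v)^{-1}$.

\begin{lemma}\label{lm:shadow}
There is $\theta\in(0,1/8]$ with the following property. Let $n\ge1$, and suppose that
\[\delta A_n(h,x)\le\theta,\qquad\dist(x,y)\le C_0\delta,\qquad\|g-h\|\le\delta.\]
If $g\ne h$, suppose also that $\sum_{j\le n}D_j(h,x)^{-1}\le W$. Write $x_j=h^j(x)$ and $y_j=g^j(y)$. Then for $j\le n$,
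\[\dist(x_j,y_j)\lesssim\delta D_j(h,x),\qquad\dist(x_j,y_j)\le\tfrac1{10},\qquad\tfrac12\le\frac{D_j(g,y)}{D_j(h,x)}\le2,\]
and $\frac14\le\rho_g(y_j)/\rho_h(x_j)\le4$ for $j<n$. In particular $\delta A_n(g,y)\le1$, and for $j<n$ the quantities $P_j$ and $\Phi_j$ of the two orbits are comparable.
\end{lemma}

\begin{proof}
Let $D_j,P_j$ refer to $(h,x)$ and put $e_j=\dist(x_j,y_j)/D_j$. As long as $e_jP_j\le1/2$, (K2) gives
\[e_{j+1}\le e_j\exp(Ce_jP_j)+C\|g-h\|/D_{j+1}.\]
Since $\delta\sum_{j<n}P_j\le\theta$, induction gives $e_j\le2(C_0+CW)\delta$ for $j\le n$, if $\theta$ is small. Also $\delta D_j\lesssim\theta$ by \eqref{eq:basic}. When $g\ne h$, we have $1/b_h(x_j)=D_j/D_{j+1}\le WP_j$ for $j<n$. In all cases, therefore, $\|g-h\|/b_h(y_j)\lesssim\delta P_j$. Now (K2) and (K3) give the comparison of the distances $\rho$, and $|\log(b_g(y_j)/b_h(x_j))|\lesssim\delta P_j$. Sum over $j$.
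\end{proof}

The \emph{binding time} at scale $\delta$ is $m=m(h,x,\delta)=\sup\{n:\delta A_n(h,x)\le\theta\}$. When it is finite, define the \emph{gain} by
\[G(h,x,\delta)=\begin{cases}\Psi_m(h,x)&\text{if }\delta A_m(h,x)\ge\theta/2,\\D_{m+1}(h,x)&\text{otherwise.}\end{cases}\]

\begin{lemma}\label{lm:bind}
Assume the hypotheses of Lemma~\ref{lm:shadow} with $n=m(h,x,\delta)$, and that $G=G(h,x,\delta)\ge1$. Then $\delta^{\ell-1}\Phi_j(g,y)\gtrsim G$ for some $j\le m$.
\end{lemma}

\begin{proof}
If $\delta A_m(h,x)\ge\theta/2$, this follows from the definition of $\Psi_m$ and Lemma~\ref{lm:shadow}.

Otherwise $\delta P_m(h,x)>\theta/2$. With $r=\delta D_m(h,x)\lesssim\theta$, we then have $\rho_h(x_m)\lesssim r$ and $\dist(x_m,y_m)\lesssim r$. Moreover $\delta/b_h(x_m)=r/G\lesssim\theta$, so (K3) applies at $x_m$ if $\theta$ was chosen small enough. Thus $\rho_g(y_m)\lesssim r$, and by (K1),
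\[b_h(x_m)\lesssim b_g(x_m)\lesssim b_g(y_m)\big(r/\rho_g(y_m)\big)^{\ell-1}.\]
Multiplying by $D_m(h,x)\asymp D_m(g,y)$ gives $G\lesssim\delta^{\ell-1}\Phi_m(g,y)$. If $\rho_g(y_m)=0$, there is nothing to prove.
\end{proof}

\subsection{Expansion for a single summable map}

\begin{lemma}\label{lm:initial}
We have $\sup_j\Phi_j(f,x)=\infty$ for every $x\in\P^1$, and $\Psi_n(f,v)\to\infty$ for every $v\in\V(f)$. Consequently
\[G_\eps:=\min\Big(\eps^{-1},\min_{v\in\V(f)}G(f,v,\eps)\Big)\longrightarrow\infty\quad\text{as }\eps\to0.\]
If $D_n(f,v)$ grows exponentially for all $v\in\V(f)$, then $G_\eps\gtrsim\eps^{-\kappa}$ for some $\kappa>0$.
\end{lemma}

\begin{proof}
Consider an orbit in $\J_f$ which contains no critical point. The \emph{level} of a time $j$ is $\lfloor\log_2(1/\Delta_j)\rfloor$. Let $\sigma(j)$ be the first later time, if any, whose level is at least that of $j$. We claim that, for any large $R$,
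\begin{equation}\label{eq:return}
\Phi_{\sigma(j)}\gtrsim R\,\Phi_j\quad\text{whenever $\Delta_j$ is small enough in terms of $R$.}
\end{equation}
Put $k=\sigma(j)$ and $\delta=\Delta_j$. Then $\Delta_k<2\delta$, and $\Delta_i>\delta$ for $j<i<k$. Let $c$ be the critical point closest to $x_k$, of local degree $\ell_c\le\ell$. Let $U_i\ni x_i$ be the pullbacks of $U_k=\widetilde B(c,R\delta)$.

Suppose that $U_i$ contains a critical point $c'$ for some $j<i<k$. Then $c'\in\J_f$, as the attracted critical orbits stay away from $\J_f$. Theorem~\ref{tm:known}(c), at scale $\alpha\delta$ with $\alpha$ a small constant, gives $\operatorname{diam}U_{i+1}<\alpha\delta$. So $x_i\in\widetilde B(c',\alpha\delta)$ and $\Delta_i\lesssim\alpha\delta$, a contradiction. Thus $U_{j+1}\to U_k$ is conformal.

By (K4) and Theorem~\ref{tm:known}(c), $\operatorname{diam}U_{j+1}\lesssim\delta$. On the other hand $U_k$ contains a disk about $x_k$ of radius $\asymp(R\delta)^{1/\ell_c}$, and $|f'(x_k)|\asymp\Delta_k^{1-1/\ell_c}$. By the Schwarz lemma,
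\[D_{k+1}/D_{j+1}\gtrsim R^{1/\ell_c}(\Delta_k/\delta)^{1-1/\ell_c}\gtrsim R^{1/\ell}(\Delta_k/\delta)^{1-1/\ell},\]
which is \eqref{eq:return}.

If such an orbit accumulates on $\Cs(f)$, iterating $\sigma$ shows that $\Phi_j$ is unbounded. An orbit which hits $\Cs(f)$ has some $\Phi_j=\infty$. For all other orbits $D_j\to\infty$, by Theorem~\ref{tm:known}(a,b) and the choice of $\chi$, and we use \eqref{eq:basic}. This proves the first assertion.

Now take the orbit of $v\in\V(f)$ and $n_1<n$. Put $\Phi^*=\max_{j<n}\Phi_j$ and $\Delta_*=\min_{n_1\le j<n}\Delta_j$. We claim that
\begin{equation}\label{eq:An}
A_n-A_{n_1}\lesssim(\Phi^*/\Delta_*)^{1/\ell}.
\end{equation}
Recall that $P_j=(\Phi_j/\Delta_j)^{1/\ell}$. Call a time \emph{deep} if its level exceeds a large fixed number. Distinct times with the same image $k$ under $\sigma$ have distinct levels, at most that of $k$. So by \eqref{eq:return} and a geometric series, the sum of $P_j$ over the deep $j\in\sigma^{-1}(k)$ is at most $P_k/2$. The times $j\in[n_1,n)$ for which $\sigma(j)$ is undefined or at least $n$ also have distinct levels, and contribute $O((\Phi^*/\Delta_*)^{1/\ell})$. This bounds the sum over the deep times. By Theorem~\ref{tm:known}(b), a maximal run $[j,k)$ of other times contributes $O(D_k)$. This is $O(P_k)$ with $k$ deep if $k<n$, and $O(\Phi_{n-1}^{1/\ell})$ if $k=n$. So \eqref{eq:An} holds.

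Given $H$, choose $n_1$ so that $D_j\ge H$ for $j\ge n_1$. Then $\Delta_*^{\ell-1}\ge H^\ell/\Phi^*$, and \eqref{eq:An} gives $(A_n-A_{n_1})^{\ell-1}\lesssim\Phi^*/H$. Since $A_n\to\infty$, we get $\liminf\Psi_n\gtrsim H$. Hence $\Psi_n\to\infty$. The times $m(f,v,\eps)$ are finite and tend to infinity, so $G_\eps\to\infty$.

Finally, suppose $D_n\gtrsim e^{\gamma n}$. By (K1), $P_j\lesssim D_j^2/D_{j+1}$, so $A_n\le C^n$ and $m(f,v,\eps)\gtrsim\log(1/\eps)$. For a small $\alpha>0$ and large $n$ we have $A_{\lceil\alpha n\rceil}\le A_n/2$. Therefore
\[A_n\le2\sum_{\alpha n\le j<n}(\Phi^*/D_{j+1})^{1/(\ell-1)},\]
so that $\Psi_n\gtrsim e^{\alpha\gamma n}$. The last assertion follows.
\end{proof}

\subsection{The large scale condition}

Here is the criterion of \cite{AGMV}, in the form that we need.

\begin{lemma}\label{lm:large}
Assume that $f$ is generic and $\J_f=\P^1$, with critical values $v_1,\dots,v_{2d-2}$. Suppose that there are $s_k\to0$ and integers $n_{k,i}$ such that
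\[s_kA_{n_{k,i}}(f,v_i)\le1\qquad\text{and}\qquad\inf_{k,i}s_kD_{n_{k,i}}(f,v_i)>0.\]
Then $[f]\in\supp(\mu_\bif)$.
\end{lemma}

\begin{proof}
In the coordinates centered at $f$, put $H_k(\zeta)=\theta s_k\zeta$ for $\|\zeta\|<1$. Let $\xi^i_n(g)=g^n(v_i(g))$. By Lemma~\ref{lm:shadow}, the maps $(\xi^i_{n_{k,i}}\circ H_k)_i$ converge along a subsequence to a map $\varphi$ with values in $(\P^1)^{2d-2}$. By \eqref{eq:der}, the $i$-th component of $D\varphi(0)$ is a nonzero multiple of $\tau_{c_i}$. So $\varphi$ is a submersion at $0$, by Proposition~\ref{prop:trans}. By \eqref{eq:Ta} and the uniform convergence of potentials,
\[d^{\sum_in_{k,i}}H_k^*\Big(\bigwedge_iT_{v_i}\Big)\longrightarrow\varphi^*\big(\mu_f^{\otimes(2d-2)}\big)\ne0.\]
Thus $T_\bif^{2d-2}$ has mass in every neighborhood of $f$.
\end{proof}

\section{Good parameters near a summable map}\label{sec:good}

\subsection{Getting a large set of good parameters}

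Fix a small $\eta\in(0,1)$, and then $N$ such that $\sum_{j>N}D_j(f,v)^{-1}\le\eta/4$ for $v\in\V(f)$. We consider maps $g=g_{t,\lambda}$ with $\|g-f\|\le\eps$, where $\eps$ is small in terms of all the constants to be chosen. A time $n$ is \emph{admissible} for $v\in\V(g)$ if
\[\sum_{N<j\le n}D_j(g,v)^{-1}\le\eta.\]
Then $\sum_{j\le n}D_j(g,v)^{-1}\le W$. Suppose in addition that $n>N$ and that the orbit of $v$ avoids $\supp\chi$ before time $n$. For $\eta$ small enough, \eqref{eq:der} gives
\begin{equation}\label{eq:speed}
|\xi_n'(t)|\ge\frac{\tau_*}2D_n(g,v)\ge\frac{\tau_*}{2\eta}\ge10\sup|c'|,
\end{equation}
where the supremum is over all points $c$ of $\Cs$, as functions of $t$, near $f$.

Let $M>2$ be a constant, to be fixed below. Along the orbit of $v$, put $\hA_n=\eps^{-1}+A_n$ and define the \emph{gap} at time $n$ by
\[\gamma_n=\begin{cases}\log(\hA_{n+1}/\hA_n)&\text{if }\hA_{n+1}>M\hA_n,\\0&\text{otherwise.}\end{cases}\]
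Set $\beta=1/(40\ell)$ and $B=(\log G_\eps)/(2\ell)$.

\begin{definition}
The map $g$ is \emph{good} (at scale $\eps$) if, for every $v\in\V(g)$ and every admissible $n$, we have $\hA_{n+1}<\infty$ and
\begin{equation}\label{eq:good}
\sum_{j\le n}\gamma_j\le\beta\log(\eps\hA_{n+1})+B.
\end{equation}
\end{definition}

\begin{proposition}\label{prop:measure}
There are $M$ and $\kappa>0$ such that, for small $\eps$ and each $\|\lambda\|\le\eps$, the set of $|t|\le\eps$ for which $g_{t,\lambda}$ is not good has area $O(\eps^2G_\eps^{-\kappa})$, uniformly in $\lambda$.
\end{proposition}

\begin{proof}
It suffices to treat one holomorphic critical value $v(t)$. Let $Q$ be a large integer and $M=Q^4$. For $p\ge0$, put $s=\eps Q^{-p}$. Let $E_p$ be the set of $|t|\le\eps$ which have an admissible time $n=n(t)$ with
\[\hA_n\le1/s\qquad\text{and}\qquad\hA_{n+1}\ge Q/s.\]
Take nested square grids, the $p$-th having mesh $\theta_1\eps Q^{-p}$, where $\theta_1\le\theta/4$ is a small constant. We claim that \emph{in each square $S$ of generation $p$, the set $E_p$ meets at most $C$ of the $Q^2$ squares of generation $p+1$, with $C$ independent of $Q$.}

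For $t\in E_p$ we have $P_n\ge Q/(2s)$. So $n>N$ when $\eps$ is small, and
\begin{equation}\label{eq:close}
\rho_g(\xi_n(t))\le2sD_n/Q\lesssim1/Q.
\end{equation}
For large $Q$ the orbit therefore has not met $\supp\chi$, and \eqref{eq:speed} holds.

If $t,t'\in E_p\cap S$ and $n=n(t)<n(t')$, then Lemma~\ref{lm:shadow}, based at $t'$ with $\delta=\theta s$, gives $\hA_{n+1}(t)\le8\hA_{n+1}(t')\le8/s$. This is false for large $Q$. Hence $n(t)=n$ is constant on $E_p\cap S$.

Fix $t_0\in E_p\cap S$ and let $D=D_n(t_0)$. By Lemma~\ref{lm:shadow}, $\xi_n$ maps the disk $\{|t-t_0|\leq\theta s\}$ into a disk of radius at most $\min(C\theta sD,1/10)$. The Cauchy estimates and \eqref{eq:speed} give, for $\theta_1$ small,
\[\dist(\xi_n(t),\xi_n(t'))\ge\tfrac14\tau_*D|t-t'|\qquad(t,t'\in S).\]
By \eqref{eq:speed}, the critical points move at speed at most $\tau_*D/20$. So if \eqref{eq:close} is realized at $t$ and $t'$ by the same holomorphic critical point, then $|t-t'|\lesssim s/Q$. Thus $E_p\cap S$ is covered by $2d-2$ sets of diameter $O(s/Q)$. This proves the claim.

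Put $\alpha=C/Q^2$, and fix $Q$ so large that also $\alpha^{\beta/2}\le1/4$. Counting squares, we see that $\bigcap_{p\in I}E_p$ has area $O(\eps^2\alpha^{|I|})$ for every finite set $I$.

View a nonzero gap $\gamma_j$ as the interval $[\log(\eps\hA_j),\log(\eps\hA_{j+1})]$. Its length exceeds $4\log Q$, so it contains at least $\gamma_j/(2\log Q)$ of the intervals $[p\log Q,(p+1)\log Q]$. If $j$ is admissible, then $t\in E_p$ for each such $p$. If \eqref{eq:good} fails, take $q=\lfloor\log_Q(\eps\hA_{n+1})\rfloor$; if $\hA_{n+1}=\infty$, take $q$ large. In both cases $t$ belongs to more than $\beta q/2+B/(2\log Q)$ of the sets $E_0,\dots,E_{q-1}$. The area of all such $t$ is at most a constant times
\[\eps^2\sum_{q\geq0}2^q\alpha^{\beta q/2+B/(2\log Q)}\le2\eps^2\alpha^{B/(2\log Q)}=2\eps^2G_\eps^{-\kappa}.\qedhere\]
\end{proof}

\subsection{One step along an orbit}

Fix $K\geq1$ so large that $G\ge K$ in Lemma~\ref{lm:bind} implies $\delta^{\ell-1}\Phi_j\ge(2M)^{2\ell}$. By Lemmas~\ref{lm:shadow} and~\ref{lm:initial}, there is $N_1\geq1$, independent of $\eps$, with the following property. If $v\in\V(g)$ is within $C_0\eps$ of $v_0\in\V(f)$, then
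\begin{equation}\label{eq:start}
\min(D_n,\Psi_n)(g,v)\ge K\quad\text{for }N_1\le n\le m(f,v_0,\eps).
\end{equation}
Fix $\delta_0>0$ such that $\delta_0A_{N_1}(g,v)\le\theta$ for all $g$ near $f$ and $v\in\V(g)$. For $0\le T\le\infty$, consider the condition
\begin{description}
\item[(H$_T$)] for all $v\in\V(g)$, every time $n\le T$ is admissible, and $\min(D_n,\Psi_n)(g,v)\ge K$ if $N_1\le n\le T$.
\end{description}

\begin{lemma}\label{lm:step}
There is $C_1\geq1$ with the following property. Let $g$ be close enough to $f$ and satisfy \textup{(H$_T$)}. For every orbit of $g$ and every time $i$ with $A_{i+1}<\infty$, there is $i'>i$ such that:
\begin{enumerate}
\item $\sum_{i<n\le i'}D_n^{-1}\le C_1D_{i+1}^{-1}$;
\item $A_{i'}-A_{i+1}\le C_1P_i$, and $A_{i'}-A_{i+1}\le P_i$ if $\Delta_i\le\delta_0$;
\item either $i'>T$, or $\Phi_{i'}\ge(2M)^{2\ell}\Phi_i$;
\item if $\Delta_i>\delta_0$, then $i'-i\le C_1$. If $\Delta_i\le\delta_0$ and $T=\infty$, there is $v\in\V(g)$ with $i'-i\le m(g,v,\Delta_i)+1$ and $\Phi_{i'}\gtrsim G(g,v,\Delta_i)\Phi_i$.
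\end{enumerate}
\end{lemma}

\begin{proof}
Put $y=x_{i+1}$ and $\delta=\Delta_i$. We take $i'=i+1+j$ for a suitable $j\ge0$. Note that $A_{i'}-A_{i+1}=P_i\,\delta A_j(g,y)$.

Suppose $\delta\le\delta_0$. By (K4), $y$ is within $C_0\delta$ of some $v\in\V(g)$, and $m=m(g,v,\delta)\ge N_1$. If $m\ge T$, take $j=T$. This does not occur for $T=\infty$, since then $A_n(g,v)\ge n/W$. If $m<T$, then $G(g,v,\delta)\ge K$, and we take the $j$ given by Lemma~\ref{lm:bind}. In both cases (1) and (2) follow from Lemma~\ref{lm:shadow}, while (3) and (4) follow from \eqref{eq:basic}.

Suppose $\delta>\delta_0$. Take the first $j$ with $\Phi_j(g,y)>(2M)^{2\ell}\delta_0^{1-\ell}$, which gives (3). Such a $j$ exists for $g=f$ by Lemma~\ref{lm:initial}. The inequality persists under perturbation of $(g,y)$; when $\Phi_j=\infty$, this follows from \eqref{eq:basic}. By compactness, $j$ is bounded uniformly in $y\in\P^1$ and in $g$ near $f$. For $k<j$, the quantity $\Phi_k(g,y)$ is bounded, so $\rho_g(g^k(y))\gtrsim D_k(g,y)^\ell$. By (K1) and induction on $k$, both $\rho_g(g^k(y))$ and $D_{k+1}(g,y)$ are bounded below for $k<j$. This gives (1), (2) and (4).
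\end{proof}

\subsection{Expansion and large scales for good parameters}

\begin{proposition}\label{prop:good}
Let $\eps$ be small, let $g$ be good and let $v\in\V(g)$. Then:
\begin{enumerate}
\item every time is admissible;
\item there are $\alpha>0$ and a set of real numbers $u>0$, of lower density at least $1-4\beta$, for each of which some $n$ satisfies $A_n(g,v)\le e^u/\eps$ and $D_n(g,v)\ge\alpha e^u$;
\item $D_n(g,v)$ grows exponentially.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{First step: a recursive inequality.} We prove (H$_T$) by induction on $T$, the case $T=0$ being trivial. In the first two steps, constants do not depend on $\eps$, $g$ or $T$.

Assume (H$_T$) and fix $v\in\V(g)$. By (K4), $v$ is within $C_0\eps$ of some $v_0\in\V(f)$. Lemmas~\ref{lm:shadow} and~\ref{lm:bind}, based at $(f,v_0)$, give $i_1\le m(f,v_0,\eps)$ such that, along the $g$-orbit of $v$,
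\begin{equation}\label{eq:first}
\Phi_{i_1}\gtrsim G_\eps\eps^{1-\ell},\qquad\hA_{i_1}\le2/\eps,\qquad\sum_{N<n\le i_1}D_n^{-1}\le\eta/2.
\end{equation}
If $T<i_1$, then $v$ meets the requirements of (H$_{T+1}$), by \eqref{eq:start} and \eqref{eq:first}. Otherwise, apply Lemma~\ref{lm:step} repeatedly to get $i_1<\dots<i_p\le T<i_{p+1}$. This is possible because $A_{T+1}<\infty$, as $g$ is good. For $k\le p$ put
\[u_k=\log(\eps\hA_{i_k+1}),\qquad z_k=\log\big(\hA_{i_k+1}^{\,\ell}/\Phi_{i_k}\big)\ge\log(1/\Delta_{i_k}).\]
For $k<p$ put $a_k=\log(\Phi_{i_{k+1}}/\Phi_{i_k})\ge2\ell\log(2M)$.

Let $C_2=\log((1+C_1)M)$ and $z_*=\log(C_1^\ell/\delta_0)$. We have
\begin{equation}\label{eq:u}
u_{k+1}-u_k\le\gamma_{i_{k+1}}+\begin{cases}C_2&\text{always,}\\\log(2M)&\text{if }z_k\ge z_*.\end{cases}
\end{equation}
This follows from Lemma~\ref{lm:step}(2). For the second line, note that if $z_k\ge z_*$ and $\Delta_{i_k}>\delta_0$, then $(\hA_{i_k+1}/P_{i_k})^\ell=\Delta_{i_k}e^{z_k}\ge C_1^\ell$. So $z_k\geq z_*$ always implies $\hA_{i_{k+1}}\le2\hA_{i_k+1}$.

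Now $z_{k+1}=z_k+\ell(u_{k+1}-u_k)-a_k$. Put $z^*=z_*+\ell C_2$ and $Z_k=\max(z_k,z^*)$. The two cases of \eqref{eq:u} give
\begin{equation}\label{eq:Z}
Z_{k+1}\le\max(Z_k-a_k/2,\,z^*)+\ell\gamma_{i_{k+1}}\le Z_k+\ell\gamma_{i_{k+1}}.
\end{equation}

\emph{Second step: closing the induction.} By \eqref{eq:first} and $\eps G_\eps\le1$, we have $Z_1\le-\log(\eps G_\eps)+\ell\gamma_{i_1}+O(1)$. The times $i_k$ with $k\le p$ are admissible, so \eqref{eq:Z} and \eqref{eq:good} give
\[z_k\le-\log(\eps G_\eps)+\ell\beta u_k+\tfrac12\log G_\eps+O(1).\]
Consider $\psi_k=\log(\Phi_{i_k}/\hA_{i_k+1}^{\,\ell-1})=u_k-\log\eps-z_k$. The last bound, and then \eqref{eq:first} with $a_k\ge1$, yield
\[\psi_k\ge\tfrac12u_k+\tfrac12\log G_\eps-O(1),\qquad\psi_k\ge k-(\ell-1)u_k+\log G_\eps-O(1).\]
Averaging with weights $1-\frac1{2\ell}$ and $\frac1{2\ell}$, we also get $\psi_k\ge\frac k{2\ell}+\frac12\log G_\eps-O(1)$.

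We have $D_{i_k+1}=\Phi_{i_k}/P_{i_k}^{\ell-1}\ge e^{\psi_k}$. For $i_k<n\le i_{k+1}$, Lemma~\ref{lm:step}(1,2) gives $\hA_n\lesssim\hA_{i_k+1}$ and $\min(D_n,\Psi_n)\gtrsim e^{\psi_k}$. Hence
\begin{equation}\label{eq:growth}
\sum_{i_1<n\le T+1}D_n^{-1}\lesssim G_\eps^{-1/2},\qquad\min(D_n,\Psi_n)\gtrsim(G_\eps\,\eps\hA_n)^{1/2}\quad(i_1<n\le T+1).
\end{equation}
Since $\eps\hA_n\ge1$ and $G_\eps\to\infty$, this proves (H$_{T+1}$) for $\eps$ small, independently of $T$. So (H$_\infty$) holds, and (1) follows.

From now on we run the construction with $T=\infty$, and let constants depend on $g$ and $\eps$. The sequence $(i_k)$ is infinite and all the above estimates hold. Since $z_k$ is bounded below and $a_k\geq1$, we have $k\le\ell u_k+O(1)$. By \eqref{eq:u} and \eqref{eq:good}, $u_{k+1}\le2u_k+O(1)$.

\emph{Third step: large scales.} Call $k$ \emph{high} if $Z_k>z^*+\ell\log(2M)$. For such $k$, \eqref{eq:Z} gives $Z_{k+1}\le Z_k-\ell\log(2M)+\ell\gamma_{i_{k+1}}$. Summing over $k$, we get
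\[\#\{k<p:\ k\text{ high}\}\cdot\log(2M)\le\beta u_p+O(1)\qquad\text{for all }p.\]
Let $\mathcal S$ be the union of the intervals $[u_k,u_k+C_2]$ over the indices $k$ which are not high. By \eqref{eq:u} and \eqref{eq:good}, the set $[0,u_p]\setminus\mathcal S$ has length at most $2\beta u_p+O(1)$. So $\mathcal S$ has lower density at least $1-4\beta$. If $k$ is not high, then $D_{i_k+1}\ge e^{\psi_k}\gtrsim e^{u_k}$, while $A_{i_k+1}\le e^{u_k}/\eps$. This proves (2).

\emph{Fourth step: exponential growth.} By \eqref{eq:growth}, $\min(D_n,\Psi_n)\gtrsim A_n^{1/2}$ for all points of $\V(g)$. So $G(g,v',\delta)\gtrsim\delta^{-1/2}$ for $v'\in\V(g)$ and $\delta\leq\delta_0$.

Put $w_k=\log(1/\Delta_{i_k})$, and let $\sum'$ run over the indices for which $w_k$ exceeds a large constant. For these indices, Lemma~\ref{lm:step}(4) gives $a_k\ge2w_k/5$, and $Z_k\ge w_k\ge z^*+w_k/5$. Hence $Z_{k+1}\le Z_k-w_k/5+\ell\gamma_{i_{k+1}}$, and
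\[\sideset{}{'}\sum_{k<p}w_k\le5\ell\beta u_p+O(1).\]

For $u\ge1$, let $n(u)$ be the largest $n$ such that $A_n(g,v')\le e^u$ for some $v'\in\V(g)$. By Lemma~\ref{lm:step}(4), $i_{k+1}-i_k\le n(w_k)+1$ for the indices in $\sum'$, and $i_{k+1}-i_k$ is bounded for the others. Follow a critical value which realizes $n(u)$, and take the first $p$ with $u_p>u+1$. Then $n(u)\le i_p$, $u_p\le2u+O(1)$ and $p=O(u)$. For large $u$ we obtain
\[n(u)\le Cu+\sideset{}{'}\sum_{k<p}n(w_k),\qquad\sideset{}{'}\sum_{k<p}w_k\le\frac u4+O(1)\le\frac u2.\]
By induction on dyadic ranges of $u$, $n(u)=O(u)$. So $A_n$ grows exponentially, and so does $D_n\gtrsim A_n^{1/2}$.
\end{proof}

\section{Typical orbits of a marked point}\label{sec:typical}

We return to the notation of Section~\ref{sec:currents}. The family need not be algebraic.

\begin{theorem}\label{tm:marked}
Let $a:\Lambda\to\P^1$ be holomorphic, let $S$ be a closed positive current of bidimension $(1,1)$ on $\Lambda$, and let $\nu=T_a\wedge S$. For $\nu$-almost every $\lambda$, the orbit of $a(\lambda)$ equidistributes towards $\mu_\lambda$ and, unless it contains a critical point, $\frac1n\log|(f_\lambda^n)'(a(\lambda))|\to L(f_\lambda)$.
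\end{theorem}

The statement is local, so we take for $\Lambda$ a ball. For a function $\varphi$ on $\Lambda\times\P^1$, write $\bar\varphi(\lambda)=\int\varphi(\lambda,\cdot)\,d\mu_\lambda$.

\begin{lemma}\label{lm:equi}
Let $\Lambda'\Subset\Lambda$ and $0<\alpha\le1$. There is $\vartheta<1$ such that, for every $\alpha$-H\"older function $\varphi$ supported in $\Lambda'\times\P^1$,
\[\Big|\int(\varphi\circ\Gamma_n-\bar\varphi)\,d\nu\Big|\lesssim\vartheta^n\|\varphi\|_{C^\alpha}.\]
\end{lemma}

\begin{proof}
By \eqref{eq:Ta}, the forms $d^{-n}\xi_n^*\omega$ have locally uniformly bounded potentials. So $\xi_n^*\omega\wedge S$ has mass $O(d^n)$ on compact sets. Let $\Omega$ be a smooth $(1,1)$-form supported in $\Lambda'\times\P^1$. Then $\Gamma_n^*\Omega\wedge S$ has total variation $O(d^n\|\Omega\|_\infty)$. If $\Omega$ restricts to zero on the fibers $\{\lambda\}\times\P^1$, each of its terms contains a differential in $\lambda$ or $\bar\lambda$. The Cauchy--Schwarz inequality then improves the bound to $O(d^{n/2}\|\Omega\|_\infty)$.

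In general, let $h(\lambda)$ be the integral of $\Omega$ on the fiber. Solve $dd^c_z\psi=\Omega-h\omega$ on each fiber, with $\int\psi\,\omega=0$. The function $\psi$ is smooth, has compact support, and $\|\psi\|_{C^2}\lesssim\|\Omega\|_{C^2}$. The form $\Omega-h\omega-dd^c\psi$ vanishes on the fibers, and $\int dd^c(\psi\circ\Gamma_n)\wedge S=0$. Moreover, by \eqref{eq:Ta},
\[d^{-n}\int h\,\xi_n^*\omega\wedge S=\int h\,d\nu-d^{-n}\int(\mathsf g\circ\Gamma_n)\,dd^ch\wedge S.\]
Altogether,
\begin{equation}\label{eq:form}
d^{-n}\int\Gamma_n^*\Omega\wedge S=\int h\,d\nu+O(d^{-n/2}\|\Omega\|_{C^2}).
\end{equation}

Now let $\varphi$ be smooth with $\|\varphi\|_{C^2}\le1$. For any $k$, integration by parts gives
\[\int\varphi\circ\Gamma_n\,d\nu=d^{-n}\int\Gamma_n^*(\varphi\hT_k)\wedge S+d^{-n}\int\big((\mathsf g-\mathsf g_k)\circ\Gamma_n\big)\,\Gamma_n^*(dd^c\varphi)\wedge S.\]
The last term is $O(d^{-k})$. The form $\varphi\hT_k$ has $C^2$ norm $O(C^k)$, and its integral on the fibers is $\bar\varphi+O(d^{-k})$. By \eqref{eq:form}, the error in the lemma is $O(d^{-k}+C^kd^{-n/2})$. Taking for $k$ a small multiple of $n$ makes it $O(\vartheta_0^n)$ with $\vartheta_0<1$.

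For H\"older $\varphi$, enlarge $\Lambda'$ slightly and regularize at scale $r$. The error becomes $O(r^\alpha+r^{-2}\vartheta_0^n)\|\varphi\|_{C^\alpha}$. Take $r=\vartheta_0^{n/3}$.
\end{proof}

\begin{lemma}\label{lm:lln}
Let $\varphi_n$, $n\geq2$, be smooth real functions with $\|\varphi_n\|_{C^2}=O(n^C)$ and $\|\varphi_n\|_\infty=O(\log n)$, locally in $\lambda$. Then $\frac1n\sum_{2\leq j<n}(\varphi_j\circ\Gamma_j-\bar\varphi_j)\to0$ $\nu$-almost everywhere.
\end{lemma}

\begin{proof}
Let $\chi_0$ be a cutoff function on $\Lambda$. Put $\psi_n=\chi_0(\varphi_n-\bar\varphi_n)$ and $X_n=\psi_n\circ\Gamma_n$. Since $\mathsf g$ is H\"older, $\psi_n$ has polynomially bounded H\"older norm.

On each fiber, $d^{-j}(f_\lambda^j)_*\psi_n$ has $\mu_\lambda$-mean zero, and its Laplacian has mass $O(d^{-j}n^C)$. As $\mu_\lambda$ has uniformly bounded potential, its norm in $L^1(\mu_\lambda)$ is $O(d^{-j}n^C)$. This is the usual proof of exponential mixing. It shows that the fiber means of $\psi_n\cdot(\psi_{n+j}\circ\hat f^j)$ are $O(d^{-j}n^C\log n)$ for $j\le n$. Lemma~\ref{lm:equi}, applied to this function, gives with a larger $C$
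\[\Big|\int X_nX_{n+j}\,d\nu\Big|\lesssim\min\big(\log^2n,\ n^C(d^{-j}+C^j\vartheta^n)\big)\qquad(0\le j\le n).\]
Let $Y_p=\sum_{p^3\le n<(p+1)^3}X_n$. In this range $j=O(p^2)=o(n)$, so $\int Y_p^2\,d\nu\lesssim p^2\log^3p$. Hence $\sum_p(Y_p/p^2)^2$ is integrable, and $Y_p=o(p^2)$ almost everywhere. An incomplete block contributes $O(p^2\log p)=o(p^3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:marked}]
Equidistribution follows from Lemma~\ref{lm:lln}, applied to each member of a countable dense set of smooth functions on $\P^1$.

Since $\mu_\lambda$ has H\"older potential, $\mu_\lambda\{|f_\lambda'|\le r\}\lesssim r^\alpha$ for some $\alpha>0$, locally uniformly in $\lambda$. Put $r_n=n^{-2/\alpha}$. Lemma~\ref{lm:equi}, applied to $\chi_0\max(0,2-|f'_\lambda|/r_n)$, shows that
\[\nu\{\lambda:\ \chi_0(\lambda)=1,\ |f'_\lambda(\xi_n(\lambda))|\le r_n\}\lesssim n^{-2}+\vartheta^n/r_n.\]
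By the Borel--Cantelli lemma, for almost every $\lambda$ we have $|f'_\lambda(\xi_n(\lambda))|>r_n$ for all large $n$.

Apply Lemma~\ref{lm:lln} to $\varphi_n=\frac12\log(|f_\lambda'|^2+r_n^2/n^2)$. Almost everywhere, $\varphi_n\circ\Gamma_n-\log|f'_\lambda(\xi_n)|\to0$. Also $\bar\varphi_n\to L(f_\lambda)$ by monotone convergence. The theorem follows.
\end{proof}

\section{The proofs of Theorems~\ref{tm:density} and~\ref{tm:typical} and of their corollaries}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{tm:density}]
We may assume that $f$ is not hyperbolic.

Suppose first that $\J_f=\P^1$, so that $\chi=0$. A good map $g$ is Collet--Eckmann by Proposition~\ref{prop:good}(3). In particular it is summable with $\J_g=\P^1$. Since $4\beta(2d-2)<1$, the $2d-2$ sets of Proposition~\ref{prop:good}(2) have an unbounded intersection. If $g$ is generic, apply Lemma~\ref{lm:large} to $g$ in place of $f$, with the scales $\eps e^{-u}$ for $u$ in this intersection. We get $g\in CE_\bif$.

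Suppose now that $\J_f\ne\P^1$. Fix $\lambda$ and a holomorphic critical value $v(t)\in\V(g_{t,\lambda})$. Let $F$ be the closed set of $t$ for which $v(t)$ is not attracted by an attracting cycle. Let $t\in F$ be such that $g=g_{t,\lambda}$ is good. The orbit of $v(t)$ avoids $\supp\chi$, so $D_n$ is the true derivative and $v(t)\in\J_g$. By Proposition~\ref{prop:good}, Lemma~\ref{lm:shadow} and \eqref{eq:speed}, there are $s_k\to0$ and $n_k$ such that the maps $\zeta\mapsto\xi_{n_k}(t+\theta s_k\zeta)$ converge on the unit disk to a nonconstant map $\varphi$ with $\varphi(0)\in\J_g$.

Since $\J_g$ is the boundary of an attracting basin, $\varphi$ sends some closed disk into that basin. For large $k$, the corresponding parameters lie outside $F$. So $t$ is not a density point of $F$, and such $t$ form a null set. Hence for almost every good $t$ all critical points are attracted, and $g$ is hyperbolic.

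In both cases, Proposition~\ref{prop:measure} and Fubini's theorem show that the exceptions fill a proportion $O(G_\eps^{-\kappa})$ of the polydisk $\{\|g-f\|\le\eps\}$. Lemma~\ref{lm:initial} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
A Collet--Eckmann map has no attracting cycle, so its Julia set is $\P^1$ by Theorem~\ref{tm:known}(a). The support of $\mu_\bif$ is closed, and it lies in the closure of the hyperbolic classes \cite{BB}. Apply Theorem~\ref{tm:density}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:typical}]
Near a generic class, $\M_d$ parametrizes a holomorphic family with marked critical points. There, for each $i$, the measure $\mu_\bif$ is a multiple of $T_{v_i}\wedge S$ with $S=\bigwedge_{j\ne i}T_{v_j}$. Almost every class is generic, so its critical values never land on critical points. Theorem~\ref{tm:marked} gives the two limits. As $L(f)>0$, the map $f$ is Collet--Eckmann and Theorem~\ref{tm:density} applies. Density passes to $\M_d$, because $CE_\bif$ is invariant under conjugacy and the quotient map is a submersion at generic maps.
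\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dim}]
Let $f$ be generic and satisfy Theorem~\ref{tm:typical}. Write $L=L(f)$ and $m=2d-2$. For each critical value $D_n=e^{nL+o(n)}$. By (K1), $\rho_f(f^n(v_i))=e^{o(n)}$, and so $A_n=e^{nL+o(n)}$. Thus
\[s_n:=\theta/\max_iA_n(f,v_i)=e^{-nL+o(n)},\qquad r_{n,i}:=s_nD_n(f,v_i)=e^{o(n)}.\]
Identify $\M_d$ near $[f]$ with a linear slice through $f$ transverse to its conjugacy class. The forms $\tau_{c_i}$ vanish on the tangent vectors $X\circ f-Df\cdot X$ to that class, so they stay independent on the slice.

On the unit ball of the slice, let $\varphi_n(\zeta)=(\xi^i_n(s_n\zeta))_i$. Read the $i$-th component in a chart centered at $f^n(v_i)$ by a rotation, and divide it by $r_{n,i}$. The resulting maps are uniformly bounded by Lemma~\ref{lm:shadow}. Their differentials at $0$ are uniformly invertible by \eqref{eq:der}. So $\varphi_n$ is injective on a fixed ball inside $\{\|\zeta\|<1/2\}$, and the image of that ball contains $\prod_iB(f^n(v_i),c\,r_{n,i})$ for some fixed $c>0$.

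Let $\chi_0$ be a cutoff in the unit ball, equal to $1$ on $\{\|\zeta\|\le1/2\}$. We use \eqref{eq:Ta} and freeze the parameter in $\mathsf g$. This changes the uniformly bounded potentials by $O(s_n^\alpha)$, where $\alpha$ is the H\"older exponent of $\mathsf g$. By the Chern--Levine--Nirenberg inequality, for some constant $c_d>0$,
\[d^{nm}\int\chi_0(\lambda/s_n)\,d\mu_\bif(\lambda)=c_d\int\chi_0\,\varphi_n^*(\mu_f^{\otimes m})+O(s_n^\alpha),\]
and the integral on the right is bounded above.

A Collet--Eckmann map satisfies $\mu_f(B(x,r))\gtrsim r^C$ for some $C$, all $x\in\J_f$ and all $r\le1$ \cite{PRS,RL2}. So that integral is at least $e^{o(n)}$. It follows that
\[\mu_\bif(B([f],s_n/2))\lesssim d^{-nm},\qquad\mu_\bif(B([f],s_n))\ge d^{-nm}e^{o(n)},\]
which gives the limit $m\log d/L$. Since $f$ is not a Latt\`es map, Zdunik's theorem \cite{Zd} gives $L>\frac12\log d$. Hence $r^{-2m}\mu_\bif(B([f],r))\to\infty$ for $\mu_\bif$-almost every $[f]$, and $\mu_\bif$ is singular.
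\end{proof}

\begin{thebibliography}{AGMV}
\small
\bibitem[As1]{As09} M. Aspenberg, \emph{Rational Misiurewicz maps for which the Julia set is not the whole sphere}, arXiv:0906.4935.
\bibitem[As2]{As13} M. Aspenberg, \emph{The Collet--Eckmann condition for rational functions on the Riemann sphere}, Math. Z. 273 (2013).
\bibitem[As3]{As21} M. Aspenberg, \emph{Slowly recurrent Collet--Eckmann maps on the Riemann sphere}, arXiv:2103.14432.
\bibitem[ABC1]{ABC1} M. Aspenberg, M. Bylund, W. Cui, \emph{Slowly recurrent Collet--Eckmann maps with non-empty Fatou set}, arXiv:2207.14046.
\bibitem[ABC2]{ABC2} M. Aspenberg, M. Bylund, W. Cui, \emph{Collet--Eckmann maps in the unicritical family}, arXiv:2402.19256.
\bibitem[Ast]{Ast} M. Astorg, \emph{Summability condition and rigidity for finite type maps}, arXiv:1602.05172.
\bibitem[AGMV]{AGMV} M. Astorg, T. Gauthier, N. Mihalache, G. Vigny, \emph{Collet, Eckmann and the bifurcation measure}, Invent. Math. 217 (2019); arXiv:1705.06114.
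\bibitem[Av]{Av} A. Avila, \emph{Infinitesimal perturbations of rational maps}, Nonlinearity 15 (2002).
\bibitem[BB]{BB} G. Bassanelli, F. Berteloot, \emph{Bifurcation currents in holomorphic dynamics on $\P^k$}, J. Reine Angew. Math. 608 (2007).
\bibitem[BC]{BC} M. Benedicks, L. Carleson, \emph{On iterations of $1-ax^2$ on $(-1,1)$}, Ann. of Math. 122 (1985).
\bibitem[BM]{BM} F. Berteloot, V. Mayer, \emph{Rudiments de dynamique holomorphe}, SMF, 2001.
\bibitem[BG]{BG} X. Buff, T. Gauthier, \emph{Perturbations of flexible Latt\`es maps}, Bull. Soc. Math. France 141 (2013).
\bibitem[DeM]{DeM} L. DeMarco, \emph{Dynamics of rational maps: Lyapunov exponents, bifurcations, and capacity}, Math. Ann. 326 (2003).
\bibitem[DT]{DT} H. De Th\'elin, \emph{The bifurcation measure is exponentially mixing}, arXiv:2405.01939.
\bibitem[DGV1]{DGV1} H. De Th\'elin, T. Gauthier, G. Vigny, \emph{The bifurcation measure has maximal entropy}, arXiv:1805.11508.
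\bibitem[DGV2]{DGV2} H. De Th\'elin, T. Gauthier, G. Vigny, \emph{Parametric Lyapunov exponents}, arXiv:2003.14355.
\bibitem[DF]{DF} R. Dujardin, C. Favre, \emph{Distribution of rational maps with a preperiodic critical point}, Amer. J. Math. 130 (2008).
\bibitem[GaS]{GaS} B. Gao, W. Shen, \emph{Summability implies Collet--Eckmann almost surely}, Ergodic Theory Dynam. Systems 34 (2014).
\bibitem[Ga]{Ga} T. Gauthier, \emph{Higher bifurcation currents, neutral cycles, and the Mandelbrot set}, Indiana Univ. Math. J. 63 (2014).
\bibitem[GS1]{GS1} J. Graczyk, G. \'Swi\k{a}tek, \emph{Harmonic measure and expansion on the boundary of the connectedness locus}, Invent. Math. 142 (2000).
\bibitem[GS2]{GS2} J. Graczyk, G. \'Swi\k{a}tek, \emph{Lyapunov exponent and harmonic measure on the boundary of the connectedness locus}, Int. Math. Res. Not. (2015).
\bibitem[JX]{JX} Z. Ji, J. Xie, \emph{DAO for curves}, arXiv:2302.02583.
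\bibitem[Le]{Le} G. Levin, \emph{Perturbations of weakly expanding critical orbits}, arXiv:1111.6270.
\bibitem[Mc]{Mc} C. McMullen, \emph{Complex dynamics and renormalization}, Princeton, 1994.
\bibitem[Mi]{Mi} J. Milnor, \emph{On Latt\`es maps}, in Dynamics on the Riemann sphere, EMS, 2006.
\bibitem[Pr]{Pr} F. Przytycki, \emph{Iterations of holomorphic Collet--Eckmann maps: conformal and invariant measures}, Trans. Amer. Math. Soc. 350 (1998).
\bibitem[PRS]{PRS} F. Przytycki, J. Rivera-Letelier, S. Smirnov, \emph{Equivalence and topological invariance of conditions for non-uniform hyperbolicity in the iteration of rational maps}, Invent. Math. 151 (2003).
\bibitem[Re]{Re} M. Rees, \emph{Positive measure sets of ergodic rational maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 19 (1986).
\bibitem[RL1]{RL1} J. Rivera-Letelier, \emph{A connecting lemma for rational maps satisfying a no-growth condition}, Ergodic Theory Dynam. Systems 27 (2007).
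\bibitem[RL2]{RL2} J. Rivera-Letelier, \emph{The maximal entropy measure detects non-uniform hyperbolicity}, Math. Res. Lett. 17 (2010).
\bibitem[RS]{RS} J. Rivera-Letelier, W. Shen, \emph{Statistical properties of one-dimensional maps under weak hyperbolicity assumptions}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).
\bibitem[Sm]{Sm} S. Smirnov, \emph{Symbolic dynamics and Collet--Eckmann conditions}, Int. Math. Res. Not. (2000).
\bibitem[Ts]{Ts} M. Tsujii, \emph{Positive Lyapunov exponents in families of one dimensional dynamical systems}, Invent. Math. 111 (1993).
\bibitem[Zd]{Zd} A. Zdunik, \emph{Parabolic orbifolds and the dimension of the maximal measure for rational maps}, Invent. Math. 99 (1990).
\end{thebibliography}

\end{document}
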